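\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title{Homogenization by noise for forced mean curvature flow\\ in arbitrary periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mean curvature flow with periodic forcing need not homogenize: a flat interface can grow fingers whose length is proportional to the elapsed time. We prove that this failure disappears when a spatially constant white noise, of any positive intensity, is added to the normal velocity. The result holds in every dimension, with no condition of coercivity, sign, or size on the forcing. It covers a general class of geometric equations, including the curvature G-equation in any Lipschitz periodic flow. The main observation is that a Cameron--Martin shift of the noise dilates the evolving set by a whole period, which keeps the width of a front bounded in probability.

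The convergence is almost sure, with an error of order $\eps^\gamma$ for every $\gamma<1/6$. The effective speed is H\"older continuous in the direction and bi-Lipschitz in the applied force, so there is no pinning interval. We also prove a central limit theorem for the position of a front, and exponential convergence to constants for periodic solutions.
\end{abstract}

\section{Introduction}

We study the large-scale motion of an interface driven by its curvature, by a periodic medium, and by an external field that fluctuates in time. We show that the fluctuations, however weak, always produce a deterministic effective law of motion.

The model problem is the motion of the boundary of a set in $\R^d$, $d\ge2$, with outward normal velocity
\begin{equation}\label{E:law}
V=-\kappa+c(x)+f+\sigma\dot W(t).
\end{equation}
Here $\kappa$ is the mean curvature, $c$ is Lipschitz and $\Z^d$-periodic, $f\in\R$ is an applied force, $\sigma>0$, and $W$ is a standard one-dimensional Brownian motion. When space and time are rescaled by $\eps$, the level set formulation of \eqref{E:law} becomes
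\begin{equation}\label{E:model}
du^\eps=\Big(\eps\tr\Big[\Big(I-\frac{Du^\eps\otimes Du^\eps}{|Du^\eps|^2}\Big)D^2u^\eps\Big]+\Big(c\Big(\frac x\eps\Big)+f\Big)|Du^\eps|\Big)dt+\sigma|Du^\eps|\circ dW^\eps,
\end{equation}
with $u^\eps(\cdot,0)=u_0$ and $W^\eps(t):=\eps W(t/\eps)$. The path $W^\eps$ has size $\sqrt\eps$, so the noise is invisible at the macroscopic scale.

For $\sigma=0$, the known homogenization theorems all restrict the medium, and counterexamples show that some restriction is necessary. For $\sigma>0$ we need none. We state the results first for \eqref{E:law}; the general assumptions are in Section \ref{S:flow}.

\subsection{The main results}

The first theorem is the homogenization result.

\begin{theorem}\label{T:introhom}
Let $c$ be Lipschitz and periodic, and let $\sigma>0$ and $f\in\R$. There is a deterministic function $\bar c(\cdot,f)$ on the unit sphere, H\"older continuous with every exponent less than $1/2$, with the following property. Almost surely, for all $u_0\in BUC(\R^d)$ and $T>0$, the solution of \eqref{E:model} converges uniformly on $\R^d\times[0,T]$, as $\eps\to0$, to the viscosity solution of
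\begin{equation}\label{E:eff}
\bar u_t=\bar c\Big(-\frac{D\bar u}{|D\bar u|},f\Big)|D\bar u|\quad\text{in }\R^d\times(0,\infty),\qquad \bar u(\cdot,0)=u_0 .
\end{equation}
If $u_0$ is Lipschitz and $0<\gamma<1/6$, the error is at most $\Lip(u_0)\eps^\gamma$ for all sufficiently small $\eps$.
\end{theorem}

Behind this is a description of the evolution of half-spaces. Start \eqref{E:law} from $\{x\cdot e<0\}$, where $|e|=1$, and let $\{h_t^-\le x\cdot e\le h_t^+\}$ be the smallest slab that contains the interface at time $t$.

\begin{theorem}\label{T:introfront}
There are $\lambda,C>0$, independent of $e$ and $f$, such that, for all $t\ge0$,
\[
\E\exp\big(\lambda(h_t^+-h_t^-)\big)\le C\qquad\text{and}\qquad |\E h_t^\pm-\bar c(e,f)t|\le C .
\]
As $t\to\infty$, $(h_t^\pm-\bar c(e,f)t)/\sqrt t$ converges in law to a nondegenerate centered Gaussian. Moreover,
\[
C^{-1}(f'-f)\le\bar c(e,f')-\bar c(e,f)\le C(f'-f)\qquad\text{whenever } f<f'.
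\]
\end{theorem}

In particular, in each direction the effective speed vanishes for exactly one value of the force. The same mechanism determines the long-time behavior on the torus.

\begin{theorem}\label{T:introtorus}
If $\eps=1$ and $u_0$ is continuous and periodic, then the solution $u$ of \eqref{E:model} converges almost surely and uniformly to a random constant as $t\to\infty$, and $\E\osc u(\cdot,t)\le Ce^{-t/C}\osc u_0$.
\end{theorem}

The constants deteriorate as $\sigma\to0$, as the deterministic counterexamples require. Nevertheless, $\bar c$ converges to the deterministic speed whenever the latter exists (Proposition \ref{P:small}). We do not claim that the exponents $1/2$ and $1/6$ are optimal.

\subsection{Background for the study of \eqref{E:law}}

Take first $\sigma=f=0$. Lions and Souganidis \cite{LShom} proved homogenization under the coercivity condition
\begin{equation}\label{E:LS}
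\inf\big(c^2-(d-1)|Dc|\big)>0,
\end{equation}
and Jang \cite{J} obtained the rate $\eps^{1/8}$ under the same condition. Dirr, Karali, and Yip \cite{DKY} treated small forcing, and Cardaliaguet, Lions, and Souganidis \cite{CLS} examined forcing that changes sign. Caffarelli and Monneau \cite{CM} showed that $c>0$ suffices in the plane but not when $d\ge3$. For positive forcing in any dimension, Gao and Kim \cite{GK} constructed a head speed and a tail speed, which may differ. Pinning is studied by Dirr and Yip \cite{DY} and by Feldman and Morfe \cite{FM}. In random media, the theorem of Armstrong and Cardaliaguet \cite{AC} uses \eqref{E:LS}, and the recent work of Fischer and Ingmanns \cite{FI} assumes instead an effective minimum speed.

The situation is similar for the curvature G-equation of combustion theory. Gao, Long, Xin, and Yu \cite{GLXY} established an effective burning velocity for planar cellular flows. Mitake, Mooney, Tran, Xin, and Yu \cite{MMTXY} proved that it fails to exist for strong three-dimensional shear flows. They single out homogenization without coercivity as a problem that needs new methods, and they ask about Arnold--Beltrami--Childress flows in particular. Our results settle this problem for every Lipschitz periodic flow once white noise is added to the normal velocity. They do not decide what happens for a given flow when $\sigma=0$.

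Equations with a term $|Du|\circ dW$ belong to the pathwise viscosity theory of Lions and Souganidis \cite{LSpath,Snotes}. Dirr, Luckhaus, and Novaga \cite{DLN} and Souganidis and Yip \cite{SY} found that this noise selects an evolution in examples where mean curvature flow is not unique. Gassiat, Gess, Lions, and Souganidis \cite{GGLS} proved convergence to constants on the torus for a large class of spatially homogeneous equations. They point out that extending their argument to $x$-dependent equations would require equicontinuity of the solutions, which was available only for convex first-order problems. Theorem \ref{T:introtorus} gives such a result for second-order equations, with a rate, and uses no equicontinuity for large times.

We are not aware of an earlier homogenization theorem for curvature flows in arbitrary periodic media.

\subsection{Organization of the paper}

Section \ref{S:discussion} explains the obstruction and the strategy. In Section \ref{S:flow} we construct the flow and prove two pathwise comparison estimates. Section \ref{S:fronts} contains the probabilistic argument and the general forms of Theorems \ref{T:introfront} and \ref{T:introtorus}. The general form of Theorem \ref{T:introhom} is proved in Section \ref{S:hom}.

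\subsection{Notation}

$B(x,r)$ and $\bar B(x,r)$ are the open and closed balls, $\hat p:=p/|p|$, and $\langle x\rangle:=(1+|x|^2)^{1/2}$. Matrices carry the Frobenius norm. $BUC$ denotes the bounded, uniformly continuous functions. For a function $u$, a set $U$, a unit vector $e$, $r\ge0$, and $a\in\R$,
\[
u^r(x):=\max_{\bar B(x,r)}u,\qquad U^r:=U+\bar B(0,r),\qquad P_e(a):=\{x:x\cdot e<a\}.
\]
The superscript $\eps$ is reserved for rescaled solutions. All paths are real-valued, continuous, and vanish at $0$. We write
\[
\xi_b(t):=\xi(t)+bt\qquad\text{and}\qquad(\theta_s\xi)(t):=\xi(s+t)-\xi(s),
\]
and $[\xi]_{\alpha,I}$ is the $\alpha$-H\"older seminorm of $\xi$ on $I$. The filtration of $W$ is $(\mathcal F_t)$, and $\|\cdot\|_q$ is the norm of $L^q(\PP)$. The value of $C$ may vary between occurrences.

\section{Fronts in periodic media}\label{S:discussion}

This section is informal and is not used in the proofs.

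\subsection{The deterministic setting}

By comparison and periodicity, the head $h_t^+$ is subadditive in $t$ and the tail $h_t^-$ is superadditive, up to bounded errors. Each therefore has an asymptotic speed, and homogenization requires the two speeds to agree. Condition \eqref{E:LS} achieves this through a gradient bound that is uniform in time. Without such a bound, a fast part of the front may run along a channel of the medium and never spread into the slow regions beside it.

\subsection{Difficulties in the presence of curvature}

A large upward excursion of $W$ ought to widen the fingers until they merge. This cannot be used path by path, because a thin finger has large curvature. It may vanish before the excursion takes effect, or remain at a critical radius throughout it.

We compare two paths instead. If a finger reaches a given height at time $1$ under $\xi$, however thin it is, then the entire front passes that height under $\xi_b$, for a fixed constant $b$. The laws of $\xi$ and $\xi_b$ on $[0,1]$ are equivalent. So either the upper halves of the fingers are likely to disappear, or the tail has a definite chance to catch up with them. In both cases the width is roughly halved.

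A second difficulty is to pass from flat fronts to curved ones, since curvature gives the equation an infinite speed of propagation. We recover a finite speed, of order almost $1/\delta$, at the cost of changing the force by $O(\delta)$. The cost is affordable because a second change of measure shows that $\bar c$ is Lipschitz in the force.

\section{The pathwise flow}\label{S:flow}

\subsection{Assumptions on the equation}

For a path $\xi$, we consider
\begin{equation}\label{E:eq}
du=F(D^2u,Du,x)\,dt+|Du|\circ d\xi,\qquad F(X,p,x):=G\big(\tr[\Sigma(\hat p,x)^TX\Sigma(\hat p,x)],p,x\big).
\end{equation}
The $d\times d$ matrix $\Sigma$ and the real function $G$ are $\Z^d$-periodic in $x$. We assume that, for some $L\ge1$ and all unit vectors $\nu,\nu'$,
\begin{equation}\label{A:Sigma}
\Sigma(\nu,x)^T\nu=0,\qquad|\Sigma|\le L,\qquad|\Sigma(\nu,x)-\Sigma(\nu',y)|\le L(|\nu-\nu'|+|x-y|),
\end{equation}
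and
\begin{equation}\label{A:G}
\left\{\begin{aligned}
&G(a,p,x)\text{ is nondecreasing in }a\text{ and positively $1$-homogeneous in }(a,p),\\
&|G(a,p,x)-G(a',q,y)|\le L\big(|a-a'|+|p-q|+|q||x-y|\big).
\end{aligned}\right.
\end{equation}
These assumptions are in force for the rest of the paper. We set
\[
K:=3L^3\qquad\text{and}\qquad M:=e^K.
\]
The law \eqref{E:law} corresponds to $\Sigma=I-\nu\otimes\nu$, $G=a+c(x)|p|$, and $\xi(t)=ft+\sigma W(t)$. The curvature G-equation with Markstein number $\mu$ and velocity field $\mathbf v$ corresponds to the same $\Sigma$ and $G=(|p|+\mu a)_+-\mathbf v(x)\cdot p$.

For $\xi\in C^1$ we use the standard level set theory \cite{BSS,CGG,G}, in which $F$ is replaced at $p=0$ by its semicontinuous envelopes. Each $u_0\in BUC(\R^d)$ gives a unique bounded viscosity solution $S_t^\xi u_0$, uniformly continuous on $\R^d\times[0,T]$. (The comparison principle under our assumptions is also contained in the proof of Lemma \ref{L:margin}, with $r=0$, and existence then follows from Perron's method.) The operators $S_t^\xi$ have these properties:
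\begin{itemize}
\item they preserve order and are contractions in the supremum norm;
\item they commute with translations by $\Z^d$, and with $u\mapsto g\circ u$ for $g$ continuous and nondecreasing;
\item $S^\xi_{s+t}=S_t^{\theta_s\xi}S_s^\xi$.
\end{itemize}

\subsection{Dependence on the path}

The two estimates of this section come from one calculation.

\begin{lemma}\label{L:double}
Let $u$ be a subsolution of \eqref{E:eq} for $\xi\in C^1$, and $v$ a supersolution for $\zeta\in C^1$. Let $\Psi(z,t)$ be $C^1$ in $t$ and $C^2$, convex, and radial in $z$, and let $\phi\in C^2$ and $\chi\in C^1$. Suppose that
\begin{equation}\label{E:Theta}
u(x,t)-v(y,t)-\Psi(x-y,t)-\phi(x)-\chi(t)
\end{equation}
has a local maximum at $(x,y,t)$ with $t>0$. Put $z:=x-y$, $q:=D\Psi(z,t)$, $Z:=D^2\Psi(z,t)$, and $\vartheta:=\min\{1,|D\phi(x)|/|q|\}$, with $\vartheta:=1$ if $q=0$. Then, for some $C=C(d,L)$,
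\[
\chi'+\Psi_t\le(\dot\xi-\dot\zeta)|q|+K|z||q|+|\dot\xi||D\phi|+C\big(|D\phi|+|D^2\phi|+|Z|\vartheta^2\big).
\]
\end{lemma}

\begin{proof}
Let $\iota>0$ and $p:=q+D\phi(x)$. By \cite[Theorem 8.3]{CIL}, there are symmetric matrices $X,Y$ with
\begin{equation}\label{E:XY}
Xw\cdot w-Yw'\cdot w'\le(Z+2\iota Z^2)(w-w')\cdot(w-w')\qquad\text{for all }w,w'\in\R^d,
\end{equation}
for which the two viscosity inequalities give
\begin{equation}\label{E:visc}
\chi'+\Psi_t\le G\big(\tr[\Sigma_1^T(X+D^2\phi)\Sigma_1],p,x\big)-G\big(\tr[\Sigma_2^TY\Sigma_2],q,y\big)+\dot\xi|p|-\dot\zeta|q|.
\end{equation}
Here $\Sigma_1=\Sigma(\nu,x)$ and $\Sigma_2=\Sigma(\nu',y)$ for some unit vectors, with $\nu=\hat p$ if $p\ne0$ and $\nu'=\hat q$ if $q\neq0$. In all cases $|\nu-\nu'|\le2\vartheta$.

Write $\Sigma_1-\Sigma_2=A+A'$ with $A:=\Sigma(\nu',x)-\Sigma(\nu',y)$. Then $|A|\le L|z|$ and $|A'|\le2L\vartheta$. If $q\ne0$, then $\nu'=\hat z$, so the columns of $A$ are orthogonal to $z$. On $z^\perp$, the matrix $Z$ is multiplication by $|q|/|z|$, and hence $\tr[A^TZA]\le L^2|z||q|$. If $q=0$, then $\tr[A^TZA]\le4L^2|Z|\vartheta^2$. Apply \eqref{E:XY} to the columns of $\Sigma_1$ and $\Sigma_2$. Since $Z\ge0$, this gives
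\[
\tr[\Sigma_1^TX\Sigma_1]-\tr[\Sigma_2^TY\Sigma_2]\le2L^2|z||q|+C|Z|\vartheta^2+C\iota|Z|^2 .
\]
Insert this in \eqref{E:visc}, use \eqref{A:G} and $2L^3+L\le K$, and let $\iota\to0$.
\end{proof}

The next lemma converts a change of the path into a dilation.

\begin{lemma}\label{L:margin}
Let $\xi,\zeta$ be $C^1$ paths and let $\rho\in C^1([0,T])$. Assume that $r:=\zeta-\xi+\rho$ satisfies $r\ge0$ and $\rho'+Kr\le0$ on $[0,T]$. Then, for $u_0\in BUC(\R^d)$ and $t\in[0,T]$,
\[
(S_t^\xi u_0)^{r(t)}\le S_t^\zeta\big(u_0^{r(0)}\big).
\]
\end{lemma}

\begin{proof}
Let $u:=S^\xi u_0$ and $v:=S^\zeta(u_0^{r(0)})$. For $A,\iota,\gamma>0$, consider \eqref{E:Theta} with
\[
\Psi:=Ae^{4Kt}g^4,\qquad g:=(|z|-r(t))_+,\qquad\phi:=\iota\langle x\rangle,\qquad\chi:=\frac\gamma{T-t}.
\]
The maximum over $\R^{2d}\times[0,T)$ is attained. We have
\[
|q|=4Ae^{4Kt}g^3,\qquad\Psi_t=(Kg-\dot r)|q|,\qquad|Z|\le CAe^{4Kt}g^2 .
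\]
Since $\vartheta^2\le\vartheta^{2/3}$, it follows that $|Z|\vartheta^2\le C'\iota^{2/3}$, where $C'$ does not depend on $\iota$. Also, $|z|-g=r$ if $q\ne0$. If the maximum occurred at a positive time, Lemma \ref{L:double} would therefore give
\[
\gamma T^{-2}\le(\rho'+Kr)|q|+C'(\iota+\iota^{2/3}),
\]
which is false for small $\iota$.

So the maximum occurs at $t=0$. There it is at most $\sup_{g\ge0}(\omega(g)-Ag^4)$, where $\omega$ is the modulus of continuity of $u_0$. Let $\iota\to0$, $\gamma\to0$, and $A\to\infty$, in this order. We obtain $u(x,t)\le v(y,t)$ whenever $|x-y|\le r(t)$.
\end{proof}

If $|\xi-\zeta|\le\delta$ on $[0,T]$, the choice $\rho(t)=\delta(2e^{K(T-t)}-1)$ is admissible. Thus, for $t\le T$,
\begin{equation}\label{E:stab}
S_t^\xi u_0\le S_t^\zeta\big(u_0^{2\delta e^{KT}}\big)\qquad\text{and}\qquad\sup|S_t^\xi u_0-S_t^\zeta u_0|\le\omega(2\delta e^{KT}).
\end{equation}
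Consequently, $\xi\mapsto S^\xi u_0$ has a unique continuous extension to all continuous paths. As in \cite{LSpath,GGLS}, this extension is what we call the solution of \eqref{E:eq}. For Brownian paths it is the Wong--Zakai, or Stratonovich, solution.

The properties of $S^\xi_t$ listed above pass to the limit. So does Lemma \ref{L:margin}: if $\xi$ and $\zeta$ are each approximated within $\delta/2$, its hypotheses hold for the approximations after adding $\delta(2e^{K(T-t)}-1)$ to $\rho$.

We record two more consequences. Taking $\zeta=\xi$ and $\rho(t)=r_0e^{-Kt}$ gives
\begin{equation}\label{E:lip}
\Lip(S_t^\xi u_0)\le e^{Kt}\Lip(u_0).
\end{equation}
Taking $\zeta=\xi_b$ and $r(t)=b(1-e^{-Kt})/K$, so that $r(1)\ge b/M$, gives
\begin{equation}\label{E:drift}
S_t^\xi u_0\le S_t^{\xi_b}u_0\quad\text{for }b\ge0,\qquad\text{and}\qquad(S_1^\xi u_0)^\delta\le S_1^{\xi_{M\delta}}u_0\quad\text{for }\delta\ge0.
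\end{equation}

\subsection{Local comparison}

From now on, all paths are locally H\"older continuous with every exponent less than $1/2$. In this subsection, $\beta\in(1,2]$ is fixed and $\alpha:=1/(1+\beta)$.

Local comparison estimates for deterministic forced curvature flows appear in \cite{AC,GK}. To handle the rough path, we regularize it at a scale matched to the permitted error and use \eqref{E:stab}. Seeger \cite{Se} uses this device to obtain error estimates for approximation schemes.

\begin{lemma}\label{L:local}
For each $\gamma\in(0,1)$ there is $C_0=C_0(d,L,\beta,\gamma)$ with the following property. Let $\ell,\Lambda\ge1$ and $[\xi]_{\alpha,[0,1]}\le\Lambda$. Let $u_0,v_0:\R^d\to[0,1]$ be $\ell$-Lipschitz, with $u_0\le v_0$ in $B(x_0,R)$ for some $R\ge C_0\Lambda^{1+\beta}\ell^\beta$. Then
\[
S_t^\xi u_0(x_0)\le S_t^\xi v_0(x_0)+\gamma\qquad\text{for all }t\in[0,1].
\]
\end{lemma}

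\begin{proof}
{\it Step 1: Regularization.} We may take $\xi$ constant after time $1$. Define $\tau$ by $\tau^\alpha=\gamma/(32M\Lambda\ell)$, and set
\[
\zeta(t):=\frac1\tau\int_0^\tau\big(\xi(t+s)-\xi(s)\big)\,ds .
\]
Then $|\zeta-\xi|\le2\Lambda\tau^\alpha$ and $|\dot\zeta|\le\Lambda\tau^{\alpha-1}\le C\Lambda^{1+\beta}\ell^\beta$. By \eqref{E:stab}, replacing $\xi$ by $\zeta$ changes each solution by at most $\gamma/8$. It suffices to prove that $u:=S^\zeta u_0$ and $v:=S^\zeta v_0$ satisfy $u(x_0,t)\le v(x_0,t)+\gamma/2$.

{\it Step 2: Doubling variables.} Let $m:=2\beta/(\beta-1)\ge4$ and $\mu:=8KM\ell/\gamma$. Consider \eqref{E:Theta} with
\[
\Psi:=(\mu|z|)^m,\qquad\phi:=3\big(\langle(x-x_0)/R\rangle-1\big),\qquad\chi:=\frac{\gamma t}4+\frac\iota{1-t}.
\]
Since $\phi\ge1$ outside $B(x_0,R)$, we have $u_0-\phi\le v_0$ everywhere. At $t=0$, the function \eqref{E:Theta} is therefore at most
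\[
\min\{1,\ell|z|\}-(\mu|z|)^m\le\ell/\mu\le\gamma/8.
\]

Suppose that its maximum exceeds $\gamma/4$. Then the maximum is attained at some $t\in(0,1)$, with $\mu|z|\le1$. By \eqref{E:lip}, $|q|\le M\ell$, so $K|z||q|\le\gamma/8$. Next,
\[
|Z|\le C\mu^2(\mu|z|)^{m-2},\qquad|q|=m\mu(\mu|z|)^{m-1},\qquad|D\phi|+|D^2\phi|\le C/R.
\]
With $a:=(m-2)/(m-1)$, the inequality $\vartheta^2\le\vartheta^a$ gives $|Z|\vartheta^2\le C\mu^{2-a}R^{-a}=C(\mu^\beta/R)^a$. Lemma \ref{L:double} now yields
\[
\frac\gamma8\le C\frac{\Lambda^{1+\beta}\ell^\beta}R+C\Big(\frac{\mu^\beta}R\Big)^a,
\]
which is false if $C_0$ is large. So the maximum is at most $\gamma/4$. Take $x=y=x_0$ and let $\iota\to0$.
\end{proof}

For an open set $U$, choose a Lipschitz $u_0:\R^d\to[0,1]$ with $\{u_0>0\}=U$, and define
\[
S_t^\xi U:=\{S_t^\xi u_0>0\}.
\]
This does not depend on the choice of $u_0$, and it is monotone in $U$. To check both claims, we may assume $t\le1$. Suppose that $\{u_0>0\}\subset\{v_0>0\}$, and let $u_k:=\min\{(u_0-1/k)_+,(k-|x|)_+\}$. The support of $u_k$ is a compact subset of $\{v_0>0\}$. So $u_k\le C_kv_0$ for some $C_k$, and $S_t^\xi u_k\le C_kS_t^\xi v_0$. By Lemma \ref{L:local}, $S_t^\xi u_k\to S_t^\xi u_0$ pointwise. Hence $\{S_t^\xi u_0>0\}\subset\{S_t^\xi v_0>0\}$.

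By relabeling, $\{S_t^\xi u>\lambda\}=S_t^\xi\{u>\lambda\}$ for all bounded Lipschitz $u$ and $\lambda\in\R$. The flow property, the invariance under $\Z^d$, \eqref{E:drift}, and the first inequality in \eqref{E:stab} all carry over to open sets. The sets $\emptyset$ and $\R^d$ are stationary. Moreover,
\begin{equation}\label{E:planes}
P_e(a+\xi(t)-Lt)\subset S_t^\xi P_e(a)\subset P_e(a+\xi(t)+Lt).
\end{equation}
Indeed, let $g:\R\to[0,1]$ be smooth, Lipschitz, nondecreasing, and positive exactly on $(0,\infty)$. For $\xi\in C^1$, the functions $g(a+\xi(t)\pm Lt-x\cdot e)$ are a supersolution and a subsolution, because $\Sigma(-e,x)^Te=0$ and $|G(0,p,x)|\le L|p|$. The resulting inequalities extend to all paths by \eqref{E:stab}.

We can now trade a small extra force for a finite domain of dependence.

\begin{proposition}\label{P:local}
There is $C=C(d,L,\beta)$ with the following property. Let $n\in\N$, $\delta\in(0,1]$, and $\Lambda\ge1$, and assume that
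\[
\max_{0\le k<n}[\xi]_{\alpha,[k,k+1]}\le\Lambda\qquad\text{and}\qquad R\ge Cn\Lambda^{1+\beta}\delta^{-\beta}.
\]
If $U,V$ are open, $U^\delta\cap B(x,R)\subset V$, $t\in[0,n]$, and $x\in S_t^\xi U$, then $x\in S_t^{\xi_{M\delta}}V$.
\end{proposition}

\begin{proof}
Let $R_1:=1+C_0\Lambda^{1+\beta}(2/\delta)^\beta$, with $C_0$ from Lemma \ref{L:local} for $\gamma=1/2$. We first show that, for $t\le1$,
\begin{equation}\label{E:onestep}
U^\delta\cap B(y,R_1)\subset V\quad\text{and}\quad y\in S_t^\xi U\qquad\Longrightarrow\qquad y\in S_t^\xi V .
\end{equation}
Put $u_0:=(1-2\dist(\cdot,U)/\delta)_+$ and $v_0:=\min\{1,2\dist(\cdot,\R^d\setminus V)/\delta\}$. In $B(y,R_1-1)$ we have $v_0=1$ wherever $u_0>0$, so $u_0\le v_0$ there. Since $U\subset\{u_0>\lambda\}$ for every $\lambda<1$, we have $S_t^\xi u_0(y)=1$. Lemma \ref{L:local} gives $S_t^\xi v_0(y)\ge1/2$, which proves \eqref{E:onestep}.

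Now choose $C$ so that $R\ge n(R_1+1)$, and set $U_k:=S_k^\xi U$ and $V_k:=S_k^{\xi_{M\delta}}V$. We claim that
\[
U_k^\delta\cap B(x,R-k(R_1+1))\subset V_k\qquad\text{for }0\le k<n .
\]
The case $k=0$ is the hypothesis. Assume the claim for $k$, and let $y'$ belong to its left side for $k+1$. Pick $y\in U_{k+1}$ with $|y-y'|\le\delta$. By \eqref{E:onestep} for the path $\theta_k\xi$, we have $y\in S_1^{\theta_k\xi}V_k$. By \eqref{E:drift}, $y'\in V_{k+1}$, and the claim follows.

For $t\in[k,k+1]$, apply \eqref{E:onestep} once more at $x$, and then the first part of \eqref{E:drift}.
\end{proof}

\section{Plane-like fronts and the effective speed}\label{S:fronts}

For the rest of the paper, $\xi(t):=ft+\sigma W(t)$. In this section, constants depend only on $d$, $L$, $\sigma$, and any indicated exponent. They do not depend on $e$ or $f$. The path functionals below are Borel, because $S_t^\xi u_0(x)$ is continuous in $(\xi,x)$ and open half-spaces are countable unions of compact sets.

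We use the Cameron--Martin theorem in the following form. If $\Phi$ depends only on the path over $[0,n]$, and $\Phi(\xi)$ is square integrable, then
\begin{equation}\label{E:CM}
\E\Phi(\xi_b)=\E[\Phi(\xi)Z_{b,n}],\qquad\text{where}\quad\E Z_{b,n}=1\quad\text{and}\quad\E Z_{b,n}^2=\exp(b^2n/\sigma^2).
\end{equation}
Set $b_0:=M\sqrt d$ and $p_0:=\frac14\exp(-b_0^2/\sigma^2)$. By the Cauchy--Schwarz inequality, every Borel set $\mathcal A$ of paths on $[0,1]$ satisfies
\begin{equation}\label{E:CMevent}
\PP(\xi_{b_0}\in\mathcal A)\ge1/2\qquad\Longrightarrow\qquad\PP(\xi\in\mathcal A)\ge p_0 .
\end{equation}

\subsection{Periodic solutions}

The mechanism is simplest on the torus.

\begin{theorem}\label{T:torus}
If $u_0$ is continuous and $\Z^d$-periodic, then
\[
\E\osc S_t^\xi u_0\le(1-p_0)^{\lfloor t\rfloor}\osc u_0,
\]
and $S_t^\xi u_0$ converges almost surely and uniformly to a random constant.
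\end{theorem}

\begin{proof}
Let $U$ be open and periodic. If $S_1^\xi U$ is nonempty, then $(S_1^\xi U)^{\sqrt d}=\R^d$, and \eqref{E:drift} gives $S_1^{\xi_{b_0}}U=\R^d$. By \eqref{E:CMevent}, either $\PP(S_1^\xi U=\emptyset)\ge1/2$ or $\PP(S_1^\xi U=\R^d)\ge p_0$. Since $\xi$ has independent increments,
\[
\PP\big(S_n^\xi U\notin\{\emptyset,\R^d\}\big)\le(1-p_0)^n .
\]
For Lipschitz $u_0$, apply this to $U=\{u_0>\lambda\}$ and integrate over $\lambda\in(\min u_0,\max u_0)$. This gives the estimate at integer times, and it extends to continuous $u_0$ by approximation. The remaining assertions follow because $\max S_t^\xi u_0$ is nonincreasing in $t$ and $\min S_t^\xi u_0$ is nondecreasing.
\end{proof}

\subsection{The width of a front}

Fix a unit vector $e$. For an open set $U$, let
\[
h^+(U):=\sup_{x\in U}x\cdot e,\qquad h^-(U):=\inf_{x\notin U}x\cdot e,\qquad w(U):=h^+(U)-h^-(U).
\]
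We call $U$ a {\it front} if $h^\pm(U)$ are finite and
\begin{equation}\label{E:birkhoff}
U+z\subset U\qquad\text{for all }z\in\Z^d\text{ with }z\cdot e\le0 .
\end{equation}
This is the Birkhoff property of Aubry--Mather theory, which is used for interfaces in \cite{CdL,GK}. A front satisfies $P_e(h^-(U))\subset U\subset P_e(h^+(U))$. The half-spaces $P_e(a)$ are fronts, and $S_t^\xi$ maps fronts to fronts. By \eqref{E:planes},
\begin{equation}\label{E:crude}
h^-(U)+\xi(t)-Lt\le h^-(S_t^\xi U)\le h^+(S_t^\xi U)\le h^+(U)+\xi(t)+Lt .
\end{equation}

\begin{lemma}\label{L:halve}
Every front $U$ satisfies
\[
\PP\Big(w(S_1^\xi U)\le\tfrac12w(U)+L+b_0\Big)\ge p_0 .
\]
\end{lemma}

\begin{proof}
{\it Step 1: The shifted tail passes the head.} Let $V:=S_1^\xi U$ and $y\cdot e<h^+(V)$. Choose $x\in V$ with $y\cdot e<x\cdot e$, and then $z\in\Z^d$ within distance $\sqrt d/2$ of $y-x-\frac{\sqrt d}2e$. Then $z\cdot e<0$ and $|x+z-y|\le\sqrt d$. By \eqref{E:birkhoff}, $y\in V^{\sqrt d}$. Hence \eqref{E:drift} gives, for every path,
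\begin{equation}\label{E:pass}
h^-(S_1^{\xi_{b_0}}U)\ge h^+(S_1^\xi U).
\end{equation}

{\it Step 2: The alternative.} Let $a:=\frac12(h^+(U)+h^-(U))$ and $g^\pm(\xi):=h^\pm(S_1^\xi U)-\xi(1)$. By \eqref{E:crude} and \eqref{E:pass},
\[
g^+\le a+\tfrac12w(U)+L,\qquad g^-\ge a-\tfrac12w(U)-L,\qquad g^-(\xi_{b_0})\ge g^+(\xi)-b_0 .
\]
The first two inequalities show that the desired bound on $g^+-g^-$ holds on each of the events $\{g^+(\xi)\le a\}$ and $\{g^-(\xi)\ge a-b_0\}$. If the first event has probability less than $1/2$, the third inequality gives $\PP(g^-(\xi_{b_0})\ge a-b_0)\ge1/2$. The second event then has probability at least $p_0$, by \eqref{E:CMevent}.
\end{proof}

Write $h_t^\pm=h_t^\pm(e,f):=h^\pm(S_t^\xi P_e(0))$ and $w_t:=h_t^+-h_t^-$.

\begin{proposition}\label{P:width}
There are $\lambda,C>0$ such that $\E\exp(\lambda w_t)\le C$ for all $t\ge0$.
\end{proposition}

\begin{proof}
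By \eqref{E:crude}, $w_t\le w_n+2L$ for $t\in[n,n+1]$. Choose $\lambda>0$ with $(1-p_0)\exp(2\lambda L)\le1-p_0/2$. Lemma \ref{L:halve} and Young's inequality give
\begin{align*}
\E[\exp(\lambda w_{n+1})\mid\mathcal F_n]&\le(1-p_0)\exp\big(\lambda(w_n+2L)\big)+\exp\big(\lambda(w_n/2+L+b_0)\big)\\
&\le(1-p_0/4)\exp(\lambda w_n)+C .
\end{align*}
Take expectations and iterate from $w_0=0$.
\end{proof}

\subsection{The effective speed and the fluctuations}

\begin{theorem}\label{T:speed}
There are numbers $\bar c(e,f)\in[f-L,f+L]$ and $\bar\sigma(e,f)>0$ such that:
\begin{enumerate}
\item[(a)] $|\E h_t^\pm-\bar ct|\le C$ and $\|h_t^\pm-\bar ct\|_q\le C_q(1+\sqrt t)$ for all $t\ge0$ and $q\ge2$;
\item[(b)] $C^{-1}(f'-f)\le\bar c(e,f')-\bar c(e,f)\le C(f'-f)$ whenever $f<f'$;
\item[(c)] $(h_t^\pm-\bar ct)/\sqrt t$ converges in law to $\mathcal N(0,\bar\sigma^2)$ as $t\to\infty$.
\end{enumerate}
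\end{theorem}

\begin{proof}
{\it Step 1: The mean.} The set $\{z\cdot e:z\in\Z^d\}$ meets every closed interval of length $1$. Comparison with lattice translates of $P_e(0)$ therefore gives
\begin{equation}\label{E:offset}
|h^\pm(S_t^\xi P_e(a))-a-h_t^\pm|\le1\qquad\text{for all }a\in\R .
\end{equation}
Let $h^\pm_{k,n}$ denote $h_n^\pm$ computed with the path $\theta_k\xi$. By the flow property and \eqref{E:offset},
\begin{equation}\label{E:add}
h_k^-+h_{k,n}^--1\le h_{k+n}^-\le h_{k+n}^+\le h_k^++h_{k,n}^++1 .
\end{equation}
So $\E h_n^++1$ is subadditive and $\E h_n^--1$ is superadditive. Their difference is bounded by Proposition \ref{P:width}. They therefore have the same asymptotic slope $\bar c$, and
\begin{equation}\label{E:fekete}
\E h_n^--1\le n\bar c\le\E h_n^++1,\qquad|\E h_n^\pm-n\bar c|\le C .
\end{equation}
By \eqref{E:crude}, $|\bar c-f|\le L$, and for $t\in[n,n+1]$,
\[
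|h_t^\pm-h_n^+-(t-n)\bar c|\le w_n+2L+\sigma|W(t)-W(n)|.
\]
It thus suffices to treat $h_n^+$ at integer times in the rest of the proof.

{\it Step 2: Approximation by independent sums.} Let $n=Nm$ with $N,m\in\N$, and set $X_k:=\E[h_n^+\mid\mathcal F_k]$. By \eqref{E:add} and \eqref{E:fekete},
\[
|X_k-h_k^+-(n-k)\bar c|\le C+w_k .
\]
The variables $Y_j:=h^+_{jm,m}-\E h_m^+$ are independent, identically distributed, and centered. The variables $X_{(j+1)m}-X_{jm}-Y_j$ are martingale differences for $(\mathcal F_{jm})_j$. By the last display, \eqref{E:add}, \eqref{E:fekete}, and Proposition \ref{P:width}, their $L^q$ norms are at most $C_q$, uniformly in $j$, $m$, and $N$. Burkholder's inequality gives
\begin{equation}\label{E:sums}
\Big\|h_{Nm}^+-\E h_{Nm}^+-\sum_{j=0}^{N-1}Y_j\Big\|_q\le C_q\sqrt N .
\end{equation}
For $m=1$ we have $|Y_j|\le\sigma|W(j+1)-W(j)|+2L$, and (a) follows.

Let $\sigma_m:=(\Var(h_m^+)/m)^{1/2}$. By \eqref{E:sums}, $|\sigma_{Nm}-\sigma_m|\le C/\sqrt m$. Comparing $\sigma_m$ and $\sigma_{m'}$ with $\sigma_{mm'}$ shows that $\sigma_m$ has a limit $\bar\sigma$. For fixed $m$, as $n\to\infty$, the variable $(h_n^+-n\bar c)/\sqrt n$ is within $C/\sqrt m+o(1)$ in $L^2$ of $n^{-1/2}\sum_{j<\lfloor n/m\rfloor}Y_j$. The latter converges in law to $\mathcal N(0,\sigma_m^2)$. Letting $m\to\infty$ proves (c), apart from the positivity of $\bar\sigma$.

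{\it Step 3: The upper bound in (b).} It is enough to consider $\delta:=f'-f\in(0,1]$. By \eqref{E:CM},
\[
\E h_n^+(e,f')-\E h_n^+(e,f)=\E\big[(h_n^+(e,f)-\E h_n^+(e,f))(Z_{\delta,n}-1)\big].
\]
Together with \eqref{E:fekete}, this gives
\begin{equation}\label{E:response}
n|\bar c(e,f')-\bar c(e,f)|\le C+\sigma_n\sqrt n\,\big(\exp(\delta^2n/\sigma^2)-1\big)^{1/2}.
\end{equation}
Since $\sigma_n\le C$, the choice $n=\lceil\delta^{-2}\rceil$ yields the upper bound.

{\it Step 4: The lower bound in (b).} We raise the force one time interval at a time. For $0\le k\le n$, let $A_k$ be the expected value of $h^+$ at time $n$ for the flow from $P_e(0)$ driven by $\xi(t)+\delta\min\{t,k\}$. By \eqref{E:fekete},
\begin{equation}\label{E:telescope}
A_n-A_0\le n\big(\bar c(e,f')-\bar c(e,f)\big)+C .
\end{equation}

Fix $k<n$. For $t\in[0,1]$, write $\sigma(W(k+t)-W(k))=\mathsf B(t)+\mathsf Nt$, where $\mathsf N\sim\mathcal N(0,\sigma^2)$ is independent of the bridge $\mathsf B$. In the path that defines $A_k$, replace $\mathsf N$ by a number $a$. Let $\Gamma(a)$ be the conditional expectation, given $\mathcal F_k$, of the resulting value of $h^+$ at time $n$. Then
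\[
A_{k+1}-A_k=\E[\Gamma(\mathsf N+\delta)-\Gamma(\mathsf N)].
\]
The function $\Gamma$ is nondecreasing, by \eqref{E:drift}. By \eqref{E:crude}, \eqref{E:offset}, and \eqref{E:fekete},
\[
\big|\Gamma(a)-a-f-h_k^+(e,f')-(n-k-1)\bar c(e,f)\big|\le C+w_k(e,f').
\]
Proposition \ref{P:width} therefore provides a constant $a_0>0$ such that $\Gamma(a_0)-\Gamma(-a_0)\ge1$ with probability at least $1/2$. Let $c_0>0$ be the minimum of the density of $\mathsf N$ on $[-a_0-1,a_0]$. Then
\[
A_{k+1}-A_k\ge c_0\,\E\int_{-a_0-\delta}^{a_0}\big(\Gamma(a+\delta)-\Gamma(a)\big)\,da\ge c_0\delta\,\E[\Gamma(a_0)-\Gamma(-a_0)]\ge\frac{c_0\delta}2 .
\]
Sum over $k$, use \eqref{E:telescope}, and let $n\to\infty$. This proves (b).

Finally, take $\delta=n^{-1/2}$ in \eqref{E:response}, use the lower bound just proved, and let $n\to\infty$. The result is $c_0/2\le\bar\sigma(\exp(\sigma^{-2})-1)^{1/2}$, so $\bar\sigma>0$.
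\end{proof}

We close the section by relating $\bar c$ to the deterministic problem. Let $H_n^\pm$ denote $h_n^\pm$ for the path $t\mapsto ft$. By \eqref{E:add}, the head and tail speeds $c^\pm:=\lim_nH_n^\pm/n$ exist.

\begin{proposition}\label{P:small}
For all $e$ and $f$,
\[
c^-\le\liminf_{\sigma\to0}\bar c(e,f)\le\limsup_{\sigma\to0}\bar c(e,f)\le c^+.
\]
\end{proposition}

\begin{proof}
By \eqref{E:stab} and \eqref{E:offset}, $|h_n^\pm-H_n^\pm|\le1+2\sigma M^n\max_{[0,n]}|W|$. Insert this in the first part of \eqref{E:fekete}, let $\sigma\to0$, and then let $n\to\infty$.
\end{proof}

\section{Homogenization and the convergence rate}\label{S:hom}

Constants may now also depend on $f$, $T$, and the exponents chosen below. For $\alpha<1/2$, the variables $[\xi]_{\alpha,[k,k+1]}$ are identically distributed and have moments of all orders. Hence, for all $\eta'>0$, $q\ge1$, and $\delta\in(0,1]$,
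\begin{equation}\label{E:holderevent}
\PP\Big(\max_{0\le k\le\delta^{-3}}[\xi]_{\alpha,[k,k+1]}>\delta^{-\eta'}\Big)\le C_q\delta^q .
\end{equation}

\subsection{Continuity in the direction}

\begin{proposition}\label{P:holder}
The function $\bar c(\cdot,f)$ is H\"older continuous with every exponent less than $1/2$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$. For distinct nearby unit vectors $e,e'$, define $\delta$ and $R$ by $R=\delta^{-2-\eta}=|e-e'|^{-1}$, and let $n:=\lceil1/\delta\rceil$. Choose $\beta-1$ and $\eta'$ small in terms of $\eta$. For small $\delta$, outside the event in \eqref{E:holderevent}, Proposition \ref{P:local} then applies with these $n,\delta,R$ and with $\Lambda=\delta^{-\eta'}$.

Consider such a path. Let $a:=h_n^-(e,f)-1$ and $x:=ae$. Then $x\in S_n^\xi P_e(0)$, and $|a|\le n(\Lambda+L)+1\le R$. Since $B(x,R)\subset B(0,2R)$,
\[
P_e(0)^\delta\cap B(x,R)\subset P_{e'}(3).
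\]
So $x\in S_n^{\xi_{M\delta}}P_{e'}(3)$. Using $x\cdot e'\ge a-1$ and \eqref{E:offset}, we find
\[
h_n^-(e,f)-h_n^+(e',f+M\delta)\le6 .
\]
For every path, the left side is at most $2Ln$, by \eqref{E:crude}. Take expectations and apply \eqref{E:holderevent} and Theorem \ref{T:speed}:
\[
\bar c(e,f)\le\bar c(e',f+M\delta)+C/n\le\bar c(e',f)+C|e-e'|^{1/(2+\eta)}.
\]
Exchanging $e$ and $e'$ completes the proof.
\end{proof}

\subsection{The flow as a monotone scheme}

We now write $\bar c(e)$ for $\bar c(e,f)$. Fix $\eta\in(0,1/2)$. For small $\delta>0$, set
\begin{equation}\label{E:scales}
n:=\lceil\delta^{-2}\rceil,\qquad R:=\delta^{-3-\eta},\qquad\Delta:=\delta^{-1-\eta}.
\end{equation}
The next lemma says that $S_n^\xi$ acts as one step of a consistent scheme for \eqref{E:eff}.

\begin{lemma}\label{L:consistent}
For small $\delta$ there is an event, of probability at least $1-C_q\delta^q$ for every $q$, on which the following hold for all bounded Lipschitz $u$, all $x\in\R^d$, and all unit vectors $e$.
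\begin{enumerate}
\item[(a)] There are $y^\pm\in\bar B(x,R)$ such that $u(y^-)\le S_n^\xi u(x)\le u(y^+)$,
\[
(x-y^+)\cdot e\le n\bar c(e)+\Delta,\qquad\text{and}\qquad(x-y^-)\cdot e\ge n\bar c(e)-\Delta .
\]
\item[(b)] $\min_{\bar B(x,R)}u\le S_t^\xi u(x)\le\max_{\bar B(x,R)}u$ for all $t\in[0,n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: The event.} Choose $\beta-1$ and $\eta'$ small in terms of $\eta$. Outside the event in \eqref{E:holderevent}, Proposition \ref{P:local} applies with radius $R-1$ to both $\xi$ and $\xi_{-M\delta}$. Take a $1/R$-net of the unit sphere with at most $CR^{d-1}$ points. We require in addition that
\[
|h_n^\pm(e',f\pm M\delta)-n\bar c(e',f\pm M\delta)|\le\Delta/2
\]
for every $e'$ in the net. Since $\sqrt n/\Delta\le2\delta^\eta$, Theorem \ref{T:speed}(a) and a union bound give the stated probability.

Given $e$, choose $e'$ in the net with $|e-e'|\le1/R$. By Theorem \ref{T:speed}(b) and Proposition \ref{P:holder},
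\[
n|\bar c(e',f\pm M\delta)-\bar c(e)|\le Cn(\delta+R^{-1/3})\le C/\delta .
\]
For small $\delta$, it follows that
\begin{equation}\label{E:net}
h_n^+(e',f+M\delta)\le n\bar c(e)+\Delta-4\qquad\text{and}\qquad h_n^-(e',f-M\delta)\ge n\bar c(e)-\Delta+4 .
\end{equation}

{\it Step 2: The point $y^+$.} Let $\lambda<S_n^\xi u(x)$ and $U:=\{u>\lambda\}$, so that $x\in S_n^\xi U$. Suppose that $(x-y)\cdot e>n\bar c(e)+\Delta$ for all $y\in U\cap\bar B(x,R)$. Then
\[
U^\delta\cap B(x,R-1)\subset V:=P_{e'}\big(x\cdot e'-n\bar c(e)-\Delta+2\big),
\]
and Proposition \ref{P:local} gives $x\in S_n^{\xi_{M\delta}}V$. But \eqref{E:offset} and \eqref{E:net} show that this set lies in $P_{e'}(x\cdot e'-1)$, a contradiction. So some $y\in\bar B(x,R)$ has $u(y)>\lambda$ and $(x-y)\cdot e\le n\bar c(e)+\Delta$. Let $\lambda\uparrow S_n^\xi u(x)$ and take a limit point.

{\it Step 3: The point $y^-$.} Let $U:=\{u>S_n^\xi u(x)\}$, so that $x\notin S_n^\xi U$. If $y^-$ did not exist, then
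\[
V^\delta\cap B(x,R)\subset U,\qquad\text{where}\quad V:=P_{e'}\big(x\cdot e'-n\bar c(e)+\Delta-2\big).
\]
By \eqref{E:offset} and \eqref{E:net}, $x\in S_n^{\xi_{-M\delta}}V$. Proposition \ref{P:local} for the path $\xi_{-M\delta}$ would then give $x\in S_n^\xi U$, a contradiction.

{\it Step 4: Intermediate times.} For the upper bound in (b), apply Proposition \ref{P:local} with $U=\{u>\max_{\bar B(x,R)}u\}$ and $V=\emptyset$. For the lower bound, apply it to $\xi_{-M\delta}$ with $U=\R^d$ and $V=\{u>\lambda\}$, where $\lambda<\min_{\bar B(x,R)}u$.
\end{proof}

\subsection{The error estimate}

Define $\bar H(p):=|p|\,\bar c(-\hat p)$ and $\bar H(0):=0$. This function is continuous, so $\bar u_t=\bar H(D\bar u)$ has a unique bounded, uniformly continuous viscosity solution for each initial datum $u_0\in BUC(\R^d)$. The rescaled solution of \eqref{E:eq} is
\[
u^\eps(x,t):=\big(S^\xi_{t/\eps}[u_0(\eps\,\cdot)]\big)(x/\eps).
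\]
For the model problem, it is the solution of \eqref{E:model}.

\begin{theorem}\label{T:hom}
Let $T>0$ and $\gamma\in(0,1/6)$. There is an almost surely positive random variable $\eps_*$, with $\PP(\eps_*<\eps)\le C_q\eps^q$ for every $q\ge1$, such that
\[
\sup_{\R^d\times[0,T]}|u^\eps-\bar u|\le\Lip(u_0)\,\eps^\gamma
\]
for all $\eps\le\eps_*$ and all bounded Lipschitz $u_0$. In particular, almost surely, $u^\eps\to\bar u$ uniformly on $\R^d\times[0,T]$ for every $u_0\in BUC(\R^d)$.
\end{theorem}

\begin{proof}
The last assertion follows from the first by density, since both solution operators are contractions. By homogeneity we may assume $\Lip(u_0)=1$. We follow the doubling argument that Crandall and Lions \cite{CL} introduced for difference schemes.

{\it Step 1: The scales.} Choose $\eta\in(0,1/2)$ with $(1-2\eta)/6>\gamma$. For small dyadic $\delta$, let $\Omega_\delta$ be the event that each of the paths $\theta_{jn}\xi$, $0\le j\le\delta^{-5}$, belongs to the event of Lemma \ref{L:consistent}. Then $\PP(\Omega_\delta^c)\le C_q\delta^q$ for every $q$. Let $\delta_*$ be the largest dyadic number, below a small deterministic threshold, such that $\Omega_\delta$ holds for all dyadic $\delta\le\delta_*$. By the Borel--Cantelli lemma it exists almost surely, and a union bound shows that $\eps_*:=\delta_*^6$ has the stated tail.

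Given $\eps\le\eps_*$, take the dyadic $\delta$ with $2^{-6}\delta^6<\eps\le\delta^6$. Set $\tau:=\eps n$, $t_j:=j\tau$, and $J:=\lceil T/\tau\rceil$. Then $2^{-6}\delta^4\le\tau\le2\delta^4$ and $J\le\delta^{-5}$.

{\it Step 2: The upper bound at the times $t_j$.} Let $A:=\max_{|p|\le1}|\bar H(p)|$, and extend $\bar u$ by $\bar u(y,s):=u_0(y)+As$ for $s<0$. The extension is $1$-Lipschitz in $y$ and $A$-Lipschitz in $s$. It is a supersolution on $\R^d\times\R$, because a test function touching it from below at a time $s\le0$ has time derivative at least $A$.

For $\iota\in(0,1)$, the function
\[
\Theta(x,y,j,s):=u^\eps(x,t_j)-\bar u(y,s)-\frac{|x-y|^2+|t_j-s|^2}{2\delta}-4\delta^{1-2\eta}t_j-\iota\langle y\rangle
\]
attains its maximum over $\R^{2d}\times\{0,\dots,J\}\times\R$ at some $(x,y,j,s)$. Let $p:=(x-y)/\delta$. Then $|p|\le2$, and the supersolution property gives
\begin{equation}\label{E:super}
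\frac{t_j-s}\delta\ge\bar H(p-\iota D\langle y\rangle).
\end{equation}

Suppose that $j\ge1$, and write $p=-|p|e$ with $|e|=1$. By Lemma \ref{L:consistent}(a) for the path $\theta_{(j-1)n}\xi$, there is $x'$ with
\[
|x'-x|\le\eps R,\qquad u^\eps(x',t_{j-1})\ge u^\eps(x,t_j),\qquad p\cdot(x'-x)\le\tau\bar H(p)+2\eps\Delta .
\]
The inequality $\Theta(x',y,j-1,s)\le\Theta(x,y,j,s)$ implies
\[
4\delta^{1-2\eta}\tau\le p\cdot(x'-x)-\tau\frac{t_j-s}\delta+\frac{\eps^2R^2+\tau^2}{2\delta}.
\]
Divide by $\tau$ and use \eqref{E:super}:
\[
4\delta^{1-2\eta}\le\bar H(p)-\bar H(p-\iota D\langle y\rangle)+\frac{2\Delta}n+\frac{\eps R^2}{2\delta n}+\frac\tau{2\delta}.
\]
By \eqref{E:scales}, the last three terms add up to at most $\frac72\delta^{1-2\eta}$. Since $\bar H$ is uniformly continuous on bounded sets, this is a contradiction for small $\iota$.

Hence $j=0$, and
\[
\max\Theta\le|x-y|+A|s|-\frac{|x-y|^2+s^2}{2\delta}\le\frac{(1+A^2)\delta}2 .
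\]
Evaluate $\Theta$ on the diagonal and let $\iota\to0$. We obtain $u^\eps(\cdot,t_j)-\bar u(\cdot,t_j)\le C\delta^{1-2\eta}$ for $0\le j\le J$.

{\it Step 3: Conclusion.} For the opposite bound, extend $\bar u$ by $u_0-As$ for $s<0$, which gives a subsolution. Replace $u^\eps-\bar u$ in $\Theta$ by $\bar u-u^\eps$, take $p=(y-x)/\delta$, and use $y^-$ in place of $y^+$. The same computation applies.

For $t\in[t_j,t_{j+1}]$, Lemma \ref{L:consistent}(b) and the Lipschitz bounds on $\bar u$ add an error of at most $\eps R+A\tau\le C\delta^2$. Altogether,
\[
\sup_{\R^d\times[0,T]}|u^\eps-\bar u|\le C\delta^{1-2\eta}\le C\eps^{(1-2\eta)/6}.
\]
This is at most $\eps^\gamma$ if the threshold in Step 1 is small enough.
\end{proof}

Theorem \ref{T:introhom} follows from Proposition \ref{P:holder} and Theorem \ref{T:hom}. Theorem \ref{T:introfront} follows from Proposition \ref{P:width} and Theorem \ref{T:speed}, and Theorem \ref{T:introtorus} follows from Theorem \ref{T:torus}.

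\end{document}
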